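\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
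\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Birkhoff coordinates for the KdV equation with quasiperiodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Diophantine frequency, we construct smooth symplectic Birkhoff coordinates for the quasiperiodic KdV equation, with no smallness assumption. Their domain is the set of smooth potentials with rapidly decaying combs. We show that this set is open, and that it is the connected component of zero in the set of data at which the flow is stable. With two or more frequencies, the actions are not analytic and the Birkhoff map is not onto.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider the quasiperiodic Schr\"odinger operator
\begin{equation}\label{eqOperator}
-\partial_x^2+u(\omega x),\qquad x\in\R,
\end{equation}
where $u$ is a real function on $\T^\nu=(\R/2\pi\Z)^\nu$. Throughout the paper, $\omega\in\R^\nu$ is fixed and Diophantine: for some $a_0,b_0>0$,
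\begin{equation}\label{eqDio}
|n\omega|\ge a_0|n|^{-b_0},\qquad n\in\Z^\nu\setminus\{0\},\quad |n|=\textstyle\sum_j|n_j|.
\end{equation}
Let $w(E)$ be the spatial mean of the Weyl function, introduced by Johnson--Moser \cite{JM}. We call $k_u=-iw$ the Marchenko--Ostrovskii map of $u$. It sends $\C_+$ into the first quadrant. On the real line, $\Re k_u$ is the rotation number and $L=\Im k_u$ is the Lyapunov exponent. Put
\[
\Lambda=\{n\in\Z^\nu\mid n\omega>0\},\qquad k_n=\tfrac12 n\omega,\qquad G_n=\{E\in\R\mid \Re k_u(E)=k_n\}.
\]
The spectrum is a half-line $[E_0,\infty)$ with the interiors of the intervals $G_n$, $n\in\Lambda$, removed.

The operator \eqref{eqOperator} is the Lax operator of the KdV equation. With $\partial_\omega=\omega\cdot\partial_\theta$, the equation for the sampling function is
\begin{equation}\label{eqKdV}
\partial_tu=-\partial_\omega^3u+6u\partial_\omega u=\partial_\omega\nabla H(u),\qquad H(u)=\int_{\T^\nu}\Big(\tfrac12(\partial_\omega u)^2+u^3\Big).
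\end{equation}
Integrals over tori are normalized. On functions of mean zero, \eqref{eqKdV} is Hamiltonian for the Gardner bracket and its symplectic form,
\[
\{F_1,F_2\}=\int_{\T^\nu}\nabla F_1\,\partial_\omega\nabla F_2,\qquad \Omega(f,g)=\int_{\T^\nu}f\,\partial_\omega^{-1}g .
\]

For $\nu=1$, this system is integrable in the strongest sense. Marchenko--Ostrovskii \cite{MO} parametrized the spectra by comb domains, and McKean--Trubowitz \cite{MT} linearized the flow on each isospectral torus. Flaschka--McLaughlin \cite{FM} found the actions, which can be written as
\begin{equation}\label{eqAction}
I_n(u)=\frac2\pi\int_{G_n}L(E)\,dE.
\end{equation}
The actions and the angles on the tori combine into Birkhoff coordinates, a real analytic symplectic diffeomorphism from the phase space onto a sequence space; see Kappeler--P\"oschel \cite{KP}. The perturbation theory of periodic KdV starts from this map.

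For $\nu\ge2$, the labels $k_n$ are dense and small divisors appear. The spectral theory of small analytic potentials was developed by Eliasson \cite{El} and by Damanik--Goldstein \cite{DG}. Their spectra are homogeneous \cite{DGL1}, their isospectral tori consist of quasiperiodic potentials \cite{DGL2}, and their KdV evolutions are almost periodic in time \cite{BDGL1}, as conjectured by Deift. For gap estimates in the discrete setting, including finite smoothness, see \cite{CW,LYZZ}. For the flow on a general reflectionless torus, see \cite{EVY,SY}. For general almost periodic data, Deift's conjecture fails \cite{CKV,Fail}. The positive results treat one isospectral torus at a time. Canonical structures transverse to the tori were found by Veselov--Novikov \cite{VN} and Krichever--Phong \cite{KrP}, on finite-dimensional manifolds of finite-gap potentials.

Binder, Damanik, Goldstein, and Luki\'c \cite{BDGL} asked whether the actions \eqref{eqAction} and the angles on the tori can serve as coordinates in the quasiperiodic case, and how much of the Hamiltonian structure survives. For small analytic potentials, they showed that the comb has exponentially decaying slits and that each $I_n$ is of class $C^1$. This paper answers their question. Neither smallness nor analyticity will be needed.

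Let $\cC$ be the space of real $C^\infty$ functions of mean zero on $\T^\nu$. Let $\fs$ be the space of complex sequences $z=(z_n)_{n\in\Lambda}$ for which all the norms $\|z\|_s=\sup_n|n|^s|z_n|$ are finite. Both are real Fr\'echet spaces, and $f\mapsto(\hat f(n))_{n\in\Lambda}$ identifies them. The symplectic form on $\fs$ is $\Omega_0(v,v')=2\sum_n\Im(\bar v_nv_n')$. We use Hamilton's notion of a smooth tame map \cite{Ham}: the map is $C^\infty$, and it and each of its derivatives locally obey estimates of the form $\|P(x)\|_s\le C_s(1+\|x\|_{s+r})$, with $r$ independent of $s$.

\begin{defi}
We denote by $\cO$ the set of $u\in\cC$ such that $k_u$ maps $\C_+$ conformally onto a comb
\[
\Pi_h=\{k\mid\Re k>0,\ \Im k>0\}\setminus\bigcup_{n\in\Lambda}(k_n,k_n+ih_n]
\]
with heights $h_n\ge0$ and $h\in\fs$. We write $\Iso(u)=\{u'\in\cC\mid k_{u'}=k_u\}$.
\end{defi}

The set $\cO$ contains all finite-gap potentials in $\cC$, however large. Our main result is the following.

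\begin{theorem}\label{thmMain}
The set $\cO$ is open and connected in $\cC$. There is a map $\Phi:\cO\to\fs$, $u\mapsto(\zeta_n(u))_{n\in\Lambda}$, with these properties.
\begin{enumerate}[(a)]
\item $\Phi$ is a bijection onto an open set $\cU\subset\fs$, and $\Phi$, $\Phi^{-1}$ are smooth tame maps. Moreover, $\Phi(0)=0$ and $D\Phi(0)f=(\hat f(n)/\sqrt{n\omega})_{n\in\Lambda}$.
\item $\Phi^*\Omega_0=\Omega$. The functions $\zeta_n$ have smooth gradients, and
\[
\{\zeta_n,\zeta_m\}=0,\qquad\{\zeta_n,\bar\zeta_m\}=i\delta_{nm}.
\]
\item $|\zeta_n|^2=I_n$, and $\zeta_n(u(\cdot+\theta))=e^{in\theta}\zeta_n(u)$.
\item $\Phi$ maps $\Iso(u)$ onto the torus $\{\zeta\mid|\zeta_n|^2=I_n(u)\text{ for all }n\}$.
\end{enumerate}
\end{theorem}

Thus the actions are $C^\infty$, Poisson commute, and determine the spectrum, and the arguments of the $\zeta_n$ are conjugate angles. Finite-gap potentials are dense in $\cO$. The openness of $\cO$ is itself a result in direct spectral theory: rapid decay of the comb persists under all small smooth perturbations. In particular, $\cO$ contains a $C^r$ ball around zero in $\cC$, and hence all sufficiently small potentials of mean zero in the analytic class of \cite{BDGL}.

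These coordinates integrate the KdV equation.

\begin{theorem}\label{thmKdV}
The function $H\circ\Phi^{-1}$ depends only on the actions. For $u_0\in\cO$, equation \eqref{eqKdV} has a unique global solution in $C^1(\R,\cC)$, given by
\[
\zeta_n(u(t))=e^{iW_nt}\zeta_n(u_0),
\]
where the real numbers $W_n$ depend only on the actions of $u_0$. It is almost periodic as a function from $\R$ to $\cC$. Every equation of the KdV hierarchy has global solutions of the same form. On $\cO$, there is also the vector-valued trace formula
\begin{equation}\label{eqTrace}
\sum_{n\in\Lambda}n\,I_n(u)=\sum_{n\in\Lambda}n\,\frac{|\hat u(n)|^2}{n\omega}.
\end{equation}
\end{theorem}

The scalar product of \eqref{eqTrace} with $\omega$ is the sum identity of \cite{BDGL}.

Although $\cO$ was defined spectrally, it is determined by the KdV dynamics. Call $u\in\cC$ \emph{stable} if, whenever $u_j\to u$ in $\cC$, there is $j_0$ such that the solutions $u_j(t)$ of \eqref{eqKdV} with data $u_j$, $j\ge j_0$, are global in $\cC$ and the set $\{u_j(t)\mid j\ge j_0,\ t\in\R\}$ is bounded in $\cC$.

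\begin{theorem}\label{thmMaximal}
The set $\cO$ is the connected component of $0$ in the set of stable data.
\end{theorem}

Consequently, no larger connected open subset of $\cC$ is homeomorphic to an open union of tori in $\fs$ in such a way that KdV acts by rotating the coordinates.

Two features of the periodic Birkhoff map are absent from Theorem~\ref{thmMain}: analyticity and surjectivity. Both fail. For $\kappa>0$, let $\cB_\kappa\subset\cC$ be the Banach space with norm $\sup_n|\hat u(n)|e^{\kappa|n|}$, which is the norm used in \cite{BDGL}.

\begin{theorem}\label{thmSharp}
Let $\nu\ge2$.
\begin{enumerate}[(a)]
\item For every $n\in\Lambda$ and $\kappa>0$, the action $I_n$ fails to be real analytic at the origin of $\cB_\kappa$.
\item $\cU\neq\fs$.
\end{enumerate}
\end{theorem}

By (a), no other choice of angles can produce analytic coordinates with these actions.

The proof constructs $\Phi^{-1}$ first, as a limit of Its--Matveev formulas. We estimate finite-gap potentials whose gap labels satisfy $|n|\le N$. The estimates come from potential theory in the comb, where the problem is linear and the distances between slits are prescribed by \eqref{eqDio}. The logarithm of the theta function turns out to be analytic and uniformly bounded in a neighborhood of size $N^{-a}$ in the amplitudes, and of \emph{fixed} size in the angles. This difference between the two directions makes the limit a tame map. Periodic approximation, in the spirit of \cite{BDGL,DGL2}, transfers the canonical relations from \cite{KP}. They show that the differential is inverted by its symplectic adjoint, so the Nash--Moser theorem applies. We use no reducibility theorem and no multiscale analysis of \eqref{eqOperator}.

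Section~\ref{secCombs} treats finite combs, and Section~\ref{secTheta} their theta functions. Section~\ref{secLimit} passes to infinite genus, and Section~\ref{secCanonical} proves the canonical relations. Theorem~\ref{thmMain} is proved in Section~\ref{secTori}, Theorems~\ref{thmKdV} and~\ref{thmMaximal} in Section~\ref{secKdV}, and Theorem~\ref{thmSharp} in Section~\ref{secSharp}.

\section{Uniform Estimates for Finite Combs}\label{secCombs}

The estimates of this section must hold for $\omega$ and for its rational approximants, so we allow general slit bases. Put
\[
b=b_0+1,\qquad s_0=2b+24\nu+25,\qquad c_0=\min\{2^{-b-4}a_0,\,(2+|\omega|_\infty)^{-1}\},\qquad \rho_n=c_0|n|^{-b}.
\]
A family of numbers $(k_n)_{n\in S}$, with $S\subset\{n\in\Z^\nu\mid0<|n|\le N\}$, is \emph{admissible} if
\begin{equation}\label{eqAdmissible}
4\rho_n\le k_n\le|n|/c_0,\qquad |k_n-k_m|\ge4\rho_n\quad\text{for }m\ne n,\ |m|\le|n|.
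\end{equation}
For example, $k_n=n\omega/2$ is admissible on every finite $S\subset\Lambda$. We fix an arbitrary $R\ge1$ and consider heights
\begin{equation}\label{eqBox}
0\le h_n\le R|n|^{-s_0},\qquad n\in S.
\end{equation}
We write $p_n=h_n^2$ and $\rho=c_0N^{-b}$. The positive constants $a,c,C$ may change from line to line. They depend only on $\nu,b,c_0,R$, and not on $N$, $S$, $(k_n)$ or $h$.

Let $y_0=c_0^2/(8R)$, and fix $N_0\ge2$ such that
\begin{equation}\label{eqN0}
R|n|^{-s_0}\le\rho_n|n|^{-24(\nu+1)}\quad\text{and}\quad\rho_n\le y_0\qquad\text{for }|n|>N_0.
\end{equation}
Write $k=x+iy$ and $\Sigma_n=[k_n-ih_n,k_n+ih_n]$. By \eqref{eqAdmissible} and \eqref{eqN0},
\begin{equation}\label{eqCone}
\Sigma_n\subset\{|y|\le|x-k_m|\}\qquad\text{if }|n|>N_0,\ m\ne n,\ |m|\le|n|.
\end{equation}

Let $E(k)$ be the conformal map of the finite comb $\Pi_h$ onto $\C_+$ whose even extension by reflection satisfies
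\[
E(k)=k^2+Qk^{-2}+O(k^{-4}),\qquad k\to\infty.
\]
It maps the imaginary axis onto $G_0=(-\infty,E_0]$, the slit $\Sigma_n$ onto an interval $G_n$, and its tip to a point $\lambda_n$. Let $L$ be the imaginary part of the inverse map, and define $I_n$ by \eqref{eqAction}. Integration by parts gives, for $g$ holomorphic near $G_n$,
\begin{equation}\label{eqContour}
\oint_{\Sigma_n}g(E)\,dk=2i\int_{G_n}g'(E)L(E)\,dE.
\end{equation}
In particular, $\oint_{\Sigma_n}E\,dk=\pi iI_n$. By symmetry, $\oint_{\Sigma_n}(k-k_n)E\,dk=0$. Integrating $kE\,dk$ over a large circle, we obtain
\begin{equation}\label{eqQ}
Q=\sum_nk_nI_n.
\end{equation}

For a signed measure $\mu$ on the slits, consider its Green potential and energy in the right half-plane,
\[
U^\mu(k)=\int\log\left|\frac{k+\overline{k'}}{k-k'}\right|d\mu(k'),\qquad\cE(\mu)=\int U^\mu\,d\mu=\frac1{2\pi}\|\nabla U^\mu\|_2^2.
\]
For continuous $f$ with compact support in that half-plane and finite Dirichlet integral,
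\begin{equation}\label{eqTest}
2\pi\left|\int f\,d\mu\right|^2\le\cE(\mu)\|\nabla f\|_2^2.
\end{equation}
If all $h_n>0$, we define a positive definite matrix $B=B(h)$ by
\begin{equation}\label{eqB}
l\cdot Bl=2\min\{\cE(\mu)\mid\mu(\Sigma_n)=l_n\text{ for all }n\},\qquad l\in\R^S.
\end{equation}
The potential of the minimizer is equal to $(Bl)_n/2$ on $\Sigma_n$.

\begin{lemma}\label{lemAnalytic}
The matrix $\tilde B=B+\diag(\log p_n)$ and the ratios $I_n/p_n$ extend holomorphically, as functions of $p$, to the $cN^{-a}$-neighborhood in $\ell^\infty(S)$ of the box defined by \eqref{eqBox}. They are bounded there by $CN^a$ and depend continuously on $(k_n)$. If $p_m=0$, the entries not involving $m$ agree with those of $S\setminus\{m\}$. At $p=0$,
\begin{equation}\label{eqAtZero}
\tilde B_{nn}=2\log(4k_n),\qquad I_n/p_n=2k_n.
\end{equation}
\end{lemma}

\begin{proof}
Parametrize $\Sigma_n$ by $k_n+ih_nt$, $t\in[-1,1]$. Let $\mu_*$ be the arcsine probability measure and $T_j$ the Chebyshev polynomials. Let $\cH_0$ be the completion of the space of finite sums $\sigma=\sum_{j\ge1}\alpha_jT_j\mu_*$ in the norm
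\[
\|\sigma\|^2=-\iint\log|t-t'|\,d\sigma\,d\sigma=\sum_j\frac{\alpha_j^2}{2j},
\]
and put $\cH=\cH_0^S$. Expansion in Chebyshev polynomials shows that $C^1$ functions define linear forms on $\cH_0$, and $C^1$ kernels define bilinear forms, with norms bounded by a constant times the $C^1$ norm.

The Green kernel between distinct slits is
\[
K_{nm}(t,t')=\tfrac12\log\big((k_n+k_m)^2+(h_nt-h_mt')^2\big)-\tfrac12\log\big((k_n-k_m)^2+(h_nt-h_mt')^2\big).
\]
On a single slit it is $-\log h_n-\log|t-t'|+K_{nn}$, with $K_{nn}=\frac12\log(4k_n^2+h_n^2(t-t')^2)$. The logarithmic potential of $\mu_*$ equals $\log2$ on $[-1,1]$. Hence the measure with components $l_n\mu_*+\sigma_n$ has energy
\[
-\sum_nl_n^2\log h_n+l\cdot A_0l+2(A_1l,\sigma)+(A\sigma,\sigma),
\]
where $A_0-(\log2)\mathrm{Id}$, $A_1$ and $A-\mathrm{Id}$ are given by the kernels $K_{nm}$. If $|\Im h_n|\le\rho$ for all $n$, the arguments of the logarithms in $K_{nm}$ have real part at least $12\rho^2$. So $A_0,A_1,A$ are holomorphic in $h$, with norms at most $CN^a$, in the $\rho$-neighborhood of the real box $|h_n|\le R|n|^{-s_0}$.

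We claim that $A\ge cN^{-a}$ on this box. Suppose first that all $h_n>0$. Define the cutoffs
\begin{equation}\label{eqCutoff}
\chi_{n,r}(x+iy)=\big(1-|x-k_n|/r\big)_+\min\{1,(R+1-|y|)_+\}.
\end{equation}
Let $f$ be the logarithmic potential of $\sigma_n$, placed on $\Sigma_n$. Since $\sigma_n$ has mass zero, $\|\nabla f\|_2^2=2\pi\|\sigma_n\|^2$. Let $\bar f$ be the mean of $f$ over the rectangle supporting $\chi_{n,\rho}$. The function $\chi_{n,\rho}(f-\bar f)$ vanishes on the other slits, and its integral against $\sigma$ is $\|\sigma_n\|^2$. By Poincar\'e's inequality, its Dirichlet integral is at most $C\rho^{-2}\|\sigma_n\|^2$. Thus \eqref{eqTest} gives $\|\sigma_n\|^2\le C\rho^{-2}(A\sigma,\sigma)$, and we sum over $n$. Changing the sign of $h_n$ amounts to the reflection $t\mapsto-t$ in the $n$-th component. This and continuity prove the claim on the whole box.

By a Neumann series, $A^{-1}$ is holomorphic and bounded by $CN^a$ in a $cN^{-a}$-neighborhood of the box. Minimizing over $\sigma$ gives
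\[
\tilde B=2(A_0-A_1^tA^{-1}A_1).
\]
The function $\Im E-2xy$ is the Green potential of a measure $\sigma$ on the slits. This measure is odd in $y$, so it lies in $\cH$, and its potential on $\Sigma_m$ is $-2k_mh_mt$. Let $\epsilon_m\in\cH$ represent the form $\sigma\mapsto\int t\,d\sigma_m$. Then $A\sigma=-2\sum_mk_mh_m\epsilon_m$. Near $\Sigma_n$, the function $E+i\int\log(k-k')\,d\sigma_n(k')$ is holomorphic. A residue computation therefore gives
\[
I_n=\frac1{\pi i}\oint_{\Sigma_n}E\,dk=-2h_n\int t\,d\sigma_n=4h_n\sum_mk_mh_m(A^{-1}\epsilon_m,\epsilon_n).
\]
The formulas for $\tilde B$ and $I_n$ are even in each $h_m$, so they are holomorphic in $p$, on a neighborhood whose radius is the square of the previous one. Since $I_n$ vanishes for $p_n=0$, the ratio $I_n/p_n$ has the same properties after we halve the radius.

If $h_m=0$, the kernels $K_{mn}(t,t')$ do not depend on $t$, so $\sigma_m$ decouples. At $h=0$ we have $A=\mathrm{Id}$, $A_1=0$ and $\|\epsilon_n\|^2=1/2$. These observations give the remaining statements.
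\end{proof}

The convergence of the theta series will come from a lower bound for $B$ on integer vectors.

\begin{lemma}\label{lemB}
There is a constant $d_*\in(0,1)$ with the following property. Let $d_n=d_*$ for $|n|\le N_0$ and $d_n=12(\nu+1)\log|n|$ for $|n|>N_0$. If all $h_n>0$, then
\[
l\cdot Bl\ge cN^{-b}\sum_nl_n^2\quad(l\in\R^S),\qquad l\cdot Bl\ge\frac34\sum_nd_n|l_n|\quad(l\in\Z^S).
\]
\end{lemma}

\begin{proof}
For the first bound, use $f=\sum_nl_n\chi_{n,\rho}$ in \eqref{eqTest}.

For the second, we define functions $g_n$ with values in $[-d_n,d_n]$. If $|n|\le N_0$, let $g_n=d_*(2\chi_{n,\rho_n}-1)$. If $|n|>N_0$, let $g_n$ be the truncation to $[-d_n,d_n]$ of
\[
\log\frac{\rho_n}{\max(|x-k_n|,|y|)}-d_n.
\]
In both cases $g_n=d_n$ on $\Sigma_n$, by \eqref{eqN0}, and $g_n=-d_n$ outside a bounded part of the strip $|x-k_n|<\rho_n$. This strip misses all other slits with $|m|\le|n|$. The function $g_n$ is constant on every slit; in the second case this follows from \eqref{eqCone}, since $g_n$ depends only on $x$ in the cone $|y|\le|x-k_n|$. Finally, $\|\nabla g_n\|_2^2\le16d_n$. This is an equality in the second case, and it holds in the first if $d_*$ is small.

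Start with $f=0$, and go through the indices with $l_n\ne0$ in order of nondecreasing $|n|$. Replace $f$ by $\max(f,g_n)$ if $l_n>0$, and by $\min(f,-g_n)$ if $l_n<0$. Before this step $|f|\le d_n$. Hence the step changes $f$ only where $g_n>-d_n$, and it makes $f=d_n\sgn l_n$ on $\Sigma_n$. Later steps do not change that value. The final function has compact support, is constant on each slit, and satisfies
\[
\int f\,d\mu=\sum_nd_n|l_n|=:M,\qquad\|\nabla f\|_2^2\le16\sum_{l_n\ne0}d_n\le16M
\]
for every $\mu$ in \eqref{eqB}. The last inequality uses integrality. By \eqref{eqTest}, $l\cdot Bl\ge\pi M/4$.
\end{proof}

To compare actions with heights, we must know that no slit is too well shielded by the others. Let $v=\Im E$. The maximum principle gives
\begin{equation}\label{eqMax}
2x(y-R)\le v\le2xy\qquad\text{on }\Pi_h.
\end{equation}

\begin{lemma}\label{lemHarnack}
Let $n\in S$.
\begin{enumerate}[(i)]
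\item If $|n|>N_0$ and $|x-k_n|\le2\rho_n$, then $v(x+i\rho_n)\ge c\rho_n^{12}$.
\item If $0<\ve\le\rho_n/2$, then $v(k_n+i(h_n+\ve))\ge c\ve^{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Harnack's inequality in the form $|\nabla\log v|\le2/\dist(\cdot,\partial\Pi_h)$.

(i) The \emph{walls at level $y$} are the imaginary axis and the slits with $h_m\ge y/2$. For such a slit, $\rho_m\ge c_0(y/2R)^{1/2}$, because $s_0\ge2b$. So for $y\le y_0$ the walls are at least $8y$ apart. Call $x+iy$ \emph{good} if its horizontal distance from each wall at level $y$ is at least $y$.

Suppose $x+iy$ is good and $y\le y_0$. If a wall is closer than $2y$, move horizontally away from it by $y$. Then move up to height $2y$. The endpoint is good. The path has length at most $2y$ and stays at distance at least $y/2$ from $\partial\Pi_h$, so $v$ changes by a factor at most $e^8<2^{12}$. Repeat until the height exceeds $y_0$, and then move straight up to height $R+1$. The last segment stays at distance at least $y_0/2$ from the boundary, and $v\ge2y_0$ at its end by \eqref{eqMax}. Hence $v\ge cy^{12}$ at good points with $y\le y_0$.

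By \eqref{eqN0}, every slit which is a wall at level $\rho_n$ has $|m|<|n|$. By \eqref{eqAdmissible}, the points in (i) are good.

(ii) Move straight up from $k_n+i(h_n+\ve)$. Stop at height $\rho_n$ if $|n|>N_0$, and at height $R+1$ otherwise. By \eqref{eqAdmissible} and \eqref{eqCone}, the distance to the boundary is at least $\min\{(y-h_n)/\sqrt2,\,c\}$ along the way. In the first case, (i) gives the lower bound $c\rho_n^{12}(\ve/\rho_n)^3$. In the second, \eqref{eqMax} gives $c\ve^3$.
\end{proof}

The next proof varies one slit at a time by Loewner's formula. For uniformly separated slits, such variations were used by Kargaev--Korotyaev \cite{KK}.

\begin{prop}\label{propActions}
On the box \eqref{eqBox}, the map $p\mapsto I$ is injective, and
\[
I_n/p_n\ge cN^{-a},\qquad\|(\partial I/\partial p)^{-1}\|\le CN^a.
\]
\end{prop}

\begin{proof}
By continuity, it suffices to estimate the Jacobian $J=\partial I/\partial p$ when all $h_n>0$. The function $\tau=((k-k_m)^2+h_m^2)^{1/2}$ maps $\C_+\setminus\Sigma_m$ onto $\C_+$. The half-disc $|\tau|<\rho$ corresponds to a subset of the strip $|x-k_m|<\rho$. So $v$ is positive and harmonic in this half-disc and vanishes on its diameter. The point $\tau=i\rho/2$ corresponds to $k_m+i(h_m+\ve)$ with $c\rho^2\le\ve\le\rho/2$. The Hopf lemma and Lemma~\ref{lemHarnack}(ii) give
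\[
\beta_m:=\frac{dE}{d\tau}(0)\ge cN^{-a}.
\]
Increasing $p_m$ by $\delta$ removes from the $E$-plane an arc perpendicular to $\R$ at $\lambda_m$, of length $\beta_m\sqrt\delta(1+o(1))$. Loewner's formula therefore reads
\[
\frac{\partial E}{\partial p_m}=\frac{\beta_m^2}{2(E-\lambda_m)}.
\]
Inserting it in \eqref{eqContour} and \eqref{eqQ}, we find
\begin{equation}\label{eqJ}
J_{nm}=-\frac{\beta_m^2}\pi\int_{G_n}\frac{L(E)\,dE}{(E-\lambda_m)^2}\le0\quad(n\ne m),\qquad\sum_nk_nJ_{nm}=\frac{\beta_m^2}2\ge cN^{-a}.
\end{equation}
It follows that $\sum_nk_n|(J\xi)_n|\ge cN^{-a}\sum_m|\xi_m|$ for all $\xi\in\R^S$, which bounds $J^{-1}$. The average of $J$ over a segment has the same two properties, which gives injectivity. Finally, $J_{nn}\ge cN^{-a}$, and integration in $p_n$ from $0$ bounds $I_n/p_n$ from below.
\end{proof}

\section{Theta Functions}\label{secTheta}

Assume first that all $h_n>0$. The map $E$ sends $\{\Re k>0\}\setminus\bigcup_n\Sigma_n$ conformally onto $\C\setminus(G_0\cup\bigcup_nG_n)$. Thus the Schottky double of the slit half-plane is the hyperelliptic curve branched at the gap edges, $E_0$ and $\infty$. We take the slits, that is, the gaps, as $a$-cycles.

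Let $U_n$ be the potential of the minimizer in \eqref{eqB} for the $n$-th unit vector. It vanishes on the imaginary axis, equals $B_{nm}/2$ on $\Sigma_m$, and has flux $2\pi\delta_{nm}$ there. Hence, up to orientation, the forms $(dU_n+i{*dU_n})/(2\pi i)$ extend to the normalized holomorphic differentials, and the Riemann matrix is $iB/2\pi$. The $b$-periods of $dk$ are $2k_n$. The Its--Matveev theorem \cite{IM}, \cite[Chapter~1]{GH} takes the following form. The functions
\begin{equation}\label{eqIM}
V(x)=-2\partial_x^2\log\sum_{l\in\Z^S}\exp\Big(-\tfrac12l\cdot Bl+i\sum_nl_n(\varphi_n+2k_nx)\Big),\qquad\varphi\in\T^S,
\end{equation}
are exactly the real finite-gap potentials with these gaps. The vector $\varphi$ is the Abel image of the Dirichlet divisor, up to sign and a half-period, and it runs bijectively over the torus of Dirichlet data. The Marchenko--Ostrovskii map of $V$ is the inverse of $E(k)$. There is no additive constant in \eqref{eqIM}, because the normalization of $E(k)$ says that $V$ has mean zero.

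Put $z_n=h_ne^{i\varphi_n}$. The sum in \eqref{eqIM} at $x=0$ is $\Theta(z,\bar z)$, where
\begin{equation}\label{eqTheta}
\Theta(\xi,\eta)=\sum_{l\in\Z^S}e^{-\frac12l\cdot\tilde B(\xi\eta)l}\prod_n\xi_n^{l_n(l_n+1)/2}\eta_n^{l_n(l_n-1)/2}.
\end{equation}
Products of vectors are taken componentwise. All exponents in the product are nonnegative integers, so \eqref{eqTheta} makes sense when gaps close. Setting $\xi_m=\eta_m=0$ gives the series for $S\setminus\{m\}$.

\begin{prop}\label{propTheta}
Let $F=\log\Theta$. If $h_n=|z_n|$ satisfies \eqref{eqBox}, then $F(e^{i\varphi}\xi,e^{-i\varphi}\eta)$ is holomorphic and bounded by $C$ on the set
\[
|\xi-z|_\infty<cN^{-a},\qquad|\eta-\bar z|_\infty<cN^{-a},\qquad|\Im\varphi|_\infty<c.
\]
\end{prop}

\begin{proof}
We first bound $\Theta$ from above. Let $\delta=cN^{-a}\le N^{-s_0}$ and $h_n'=h_n+\delta$. Then $h'$ satisfies \eqref{eqBox} with $R+1$ in place of $R$, and we use Section~\ref{secCombs} with that value. We have $|\xi_n|,|\eta_n|\le h_n'$ and $|\xi\eta-h'^2|_\infty\le C\delta$. By Lemma~\ref{lemAnalytic}, Cauchy's estimate and the first bound of Lemma~\ref{lemB}, we can choose $a,c$ so that
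\[
\big|l\cdot(\tilde B(\xi\eta)-\tilde B(h'^2))l\big|\le\tfrac12l\cdot B(h')l.
\]
Let $|\Im\varphi|_\infty\le d_*/12$. By the second bound of Lemma~\ref{lemB}, the $l$-th term of $\Theta(e^{i\varphi}\xi,e^{-i\varphi}\eta)$ has modulus at most
\[
\exp\Big(-\tfrac14l\cdot B(h')l+\sum_n|l_n||\Im\varphi_n|\Big)\le\prod_ne^{-d_n|l_n|/12}.
\]
Since $e^{-d_n/12}=|n|^{-\nu-1}$ for $|n|>N_0$, the sum over $l$ is at most $C$.

Next we bound $f(\varphi)=\Theta(e^{i\varphi}h,e^{-i\varphi}h)$ from below for real $\varphi$. We may delete the indices with $h_n=0$. We use a duplication inequality of Regev and Stephens-Davidowitz \cite{RS}, and recall its proof. For $\gamma\in(\Z/2\Z)^S$, define the real functions
\[
f_\gamma(\varphi)=\sum_{l\equiv\gamma\ (\mathrm{mod}\ 2)}e^{-l\cdot Bl/4+il\cdot\varphi/2}.
\]
Substituting $l\pm l'$ in the product of two series gives $f(\varphi)f(\varphi')=\sum_\gamma f_\gamma(\varphi+\varphi')f_\gamma(\varphi-\varphi')$. In particular,
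\[
f(\varphi)^2=\sum_\gamma f_\gamma(2\varphi)f_\gamma(0),\qquad\sum_\gamma f_\gamma(\varphi)^2=f(\varphi)f(0).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqDuplication}
f(2\varphi)/f(0)\ge\big(f(\varphi)/f(0)\big)^4.
\end{equation}
Now $f(0)\ge1$, and the upper bound with Cauchy's estimate gives $|f(\varphi)-f(0)|\le C|\varphi|_\infty$. So $f(\varphi)\ge f(0)/2$ for $|\varphi|_\infty\le c$. A bounded number of applications of \eqref{eqDuplication} gives $f\ge c$ on the whole torus.

Finally, shrink the three radii by a constant factor. By Cauchy's estimate, $\Re\Theta\ge c$ on the resulting set, so the principal logarithm is holomorphic and bounded there.
\end{proof}

\section{Passage to Infinite Genus}\label{secLimit}

We return to $k_n=n\omega/2$. Let $\fs_N$ be the space of sequences supported in $|n|\le N$, and $\pi_N$ the projection onto it. For $z\in\fs_N$, write $F(z)=F(z,\bar z)$ and $(R_\theta z)_n=e^{in\theta}z_n$, and define
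\begin{equation}\label{eqPsi}
\Psi(z)(\theta)=-2\partial_\omega^2F(R_\theta z),\qquad Z(z)_n=\varrho_nz_n,\qquad\varrho_n=\sqrt{I_n/p_n}\,\big|_{p=|z|^2}.
\end{equation}
These definitions do not depend on $N$. The potential $\Psi(z)(\omega x)$ is \eqref{eqIM}, and $|Z(z)_n|^2$ is its $n$-th action. The following lemma turns our estimates into statements about infinite sequences.

\begin{lemma}\label{lemTame}
Let $X$ be $\fs$ or $\fs\times\fs$, and $X_N=\pi_NX$. Let $P:\bigcup_NX_N\to\fs$ be $C^\infty$ on each $X_N$. Suppose that for all $R$ and $j\ge0$ there is $a_j$ such that, for all $s\ge0$ and $N$,
\begin{equation}\label{eqTameHyp}
\|D^jP(x)[v_1,\dots,v_j]\|_s\le C_{j,s,R}N^{s+a_j}\prod_i\|v_i\|_0,\qquad x,v_i\in X_N,\quad\|x\|_{s_0}\le R.
\end{equation}
Then $P$ extends uniquely to a smooth tame map $X\to\fs$.
\end{lemma}

\begin{proof}
Let $P_N=P\circ\pi_N$ and $r=\max(a_j,a_{j+1})+1$. Assume $\|x\|_{s_0}\le R$ and $\|v_i\|_0\le R$. By the mean value theorem in $X_{2N}$,
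\begin{align*}
\|(D^jP_{2N}-D^jP_N)(x)[v_1,\dots,v_j]\|_s&\le C_{j,s,R}N^{s+r-1}\Big(\|x-\pi_Nx\|_0+\sum_i\|v_i-\pi_Nv_i\|_0\Big)\\
&\le C_{j,s,R}N^{-1}\Big(\|x\|_{s+r}+\sum_i\|v_i\|_{s+r}\Big).
\end{align*}
Sum over dyadic $N$. All derivatives converge locally uniformly in each norm, and the limits obey tame estimates with $r$ independent of $s$.
\end{proof}

We take transposes with respect to the pairing $\langle v,v'\rangle=2\Re\sum_n\bar v_nv_n'$ on $\fs$. It corresponds to the pairing $\int fg$ on $\cC$.

\begin{prop}\label{propTame}
The maps $\Psi$ and $Z$ extend to smooth tame maps on $\fs$. The map $Z$ is a bijection onto an open set $\cU$, with smooth tame inverse, and $Z(z)_n=0$ if and only if $z_n=0$. Let
\[
\Xi=\Psi\circ Z^{-1}:\cU\to\cC.
\]
Then $(\zeta,f)\mapsto D\Xi(\zeta)^tf$ is a smooth tame map $\cU\times\cC\to\fs$.
\end{prop}

\begin{proof}
We verify \eqref{eqTameHyp} for several maps. Let $z\in\fs_N$ with $\|z\|_{s_0}\le R$.

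\emph{The map $\Psi$.} Apply Proposition~\ref{propTheta} with $\varphi_n=n\theta$. The $j$-th derivative of $F(R_\theta z)$ in $z$ is holomorphic for $|\Im\theta|_\infty<c/N$ and bounded there by $C_jN^{aj}$. Its $m$-th Fourier coefficient is therefore at most $C_jN^{aj}e^{-c|m|/N}$. This gives \eqref{eqTameHyp} with $a_j=aj+2$.

\emph{The map $(z,f)\mapsto D\Psi(z)^tf$.} Let $f$ be a trigonometric polynomial of degree at most $N$. For any $n\in\Lambda$,
\begin{equation}\label{eqTranspose}
(D\Psi(z)^tf)_n=\int f\,\partial_{\bar z_n}\Psi(z)=-2\int(\partial_\omega^2f)(\theta)\,e^{-in\theta}(\partial_{\eta_n}F)(R_\theta z)\,d\theta.
\end{equation}
Apply Proposition~\ref{propTheta} at the scale $M=\max(N,|n|)$, with $\varphi_m=m\theta$ for $|m|\le N$ and $\varphi_m=0$ otherwise. This is allowed because $z_m=0$ for $|m|>N$. Thus $(\partial_{\eta_n}F)(R_\theta z)$ is holomorphic in the strip $|\Im\theta|_\infty<c/N$, whose width does not depend on $n$. Its $j$-th derivative along $\fs_N$ is bounded there by $C_jM^{a(j+1)}$. So the $j$-th derivative of \eqref{eqTranspose} is at most $C_jM^{a(j+1)+\nu+2}e^{-c|n|/N}$, which gives \eqref{eqTameHyp}.

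\emph{The map $Z$.} By Lemma~\ref{lemAnalytic} and Proposition~\ref{propActions}, the derivatives of $\varrho_n^{\pm1}$ of each order are polynomially bounded in $N$. Since $Z(\fs_N)\subset\fs_N$, this gives \eqref{eqTameHyp}.

\emph{The inverse of $DZ$.} Let $\zeta=Z(z)$ and $\dot\zeta=DZ(z)\dot z$ with $\dot z\in\fs_N$. We recover $\dot z$ from
\[
\dot I_n=2\Re(\bar\zeta_n\dot\zeta_n),\qquad\dot p=J^{-1}\dot I,\qquad\dot z_n=\varrho_n^{-1}\big(\dot\zeta_n-z_n\,\partial_p\varrho_n\cdot\dot p\big).
\]
So $DZ(z)$ is invertible on $\fs_N$, with inverse bounded by $CN^a$. The derivatives of the inverse are then polynomially bounded as well. On the coordinates with $|n|>N$, $DZ(z)$ acts diagonally. Hence $DZ(z)^{-1}v$ and $(DZ(z)^{-1})^tv$ are defined consistently for finitely supported $(z,v)$, and both satisfy \eqref{eqTameHyp}.

Lemma~\ref{lemTame} extends all these maps. The identities defining inverses and transposes persist by continuity. We now use the Nash--Moser theorem \cite[Theorem~III.1.1.1]{Ham}: a smooth tame map between tame Fr\'echet spaces, whose differentials are invertible on an open set with a smooth tame family of inverses, has smooth tame local inverses. It applies to $Z$, so $\cU$ is open.

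The map $Z$ commutes with the rotation of each coordinate, and $z_n=0$ implies $Z(z)_n=0$. If $z_n\ne0$ and $Z(z)_n=0$, then $Z$ would be constant on a circle through $z$, which is impossible. Next, $Z$ is injective on finitely supported sequences, by Proposition~\ref{propActions}. If two points had the same image, every nearby finitely supported $\zeta$ would have two preimages, both finitely supported. So $Z$ is injective. Finally, $D\Xi^t=(DZ^{-1})^tD\Psi^t$ is a composition of smooth tame maps.
\end{proof}

By \eqref{eqAtZero}, $\Theta(z,\bar z)=1+\sum_n(z_n+\bar z_n)/(4k_n)+O(|z|^2)$ on $\fs_N$, and $\varrho_n(0)=\sqrt{2k_n}$. Therefore
\begin{equation}\label{eqLinear}
\Xi(0)=0,\qquad D\Xi(0)v=\sum_{n\in\Lambda}\sqrt{n\omega}\,\big(v_ne^{in\theta}+\bar v_ne^{-in\theta}\big).
\end{equation}

\section{Periodic Approximation and Canonical Relations}\label{secCanonical}

We use the following result of Kappeler--P\"oschel \cite[Chapter~III]{KP}, rescaled to period $T$ and written in complex notation. Here $\bbE$ denotes the mean in $x$, and it replaces $\int_{\T^\nu}$ in the Gardner bracket. There is a real analytic symplectic diffeomorphism from the real $T$-periodic $L^2$ functions of mean zero onto the sequences with $\sum_{j\ge1}j|\zeta_j|^2<\infty$. Its differential at $0$ is $V\mapsto(\hat V(j)/\sqrt{2\pi j/T})_j$. The numbers $|\zeta_j|^2$ are the actions. Up to signs and constants, the arguments of the $\zeta_j$ are the Abel sums of the Dirichlet divisor, with gap edges as base points and differentials normalized by the cycles around the gaps.

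On finite-gap potentials, these are the coordinates $Z(z)$ constructed above with the bases $\pi j/T$. Indeed, the moduli agree. By the description of $\varphi$ in \eqref{eqIM}, the arguments agree up to signs and shifts, which take finitely many values and so do not depend on the positive heights. The computation \eqref{eqLinear} shows that the two differentials at $0$ agree, so these signs and shifts are trivial.

In particular, let $\Xi_T$ be the inverse of the periodic Birkhoff map, and let $f,g$ be smooth, real and $T$-periodic. Computing the bracket of $V\mapsto\bbE(gV)$ and $V\mapsto\bbE(fV)$ in Birkhoff coordinates gives
\begin{equation}\label{eqPeriodicComplete}
\bbE(g\,\partial_xf)=2\Re\sum_{j\ge1}i\;\overline{\bbE(g\,\partial_{\bar\zeta_j}\Xi_T)}\;\bbE(f\,\partial_{\bar\zeta_j}\Xi_T).
\end{equation}

\begin{prop}\label{propCanonical}
At every point of $\cU$,
\begin{equation}\label{eqCanonical}
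iD\Xi^t\,\partial_\omega^{-1}D\Xi=\mathrm{Id},\qquad D\Xi\;iD\Xi^t=\partial_\omega.
\end{equation}
Consequently, $\Xi^*\Omega=\Omega_0$, and $\Xi$ has a smooth tame local inverse near every point.
\end{prop}

\begin{proof}
The operator $\partial_\omega^{-1}$ is tame on $\cC$ by \eqref{eqDio}. Since $\Omega_0(v,v')=\langle v,-iv'\rangle$, the first identity is equivalent to $\Xi^*\Omega=\Omega_0$. Together, the identities say that $iD\Xi^t\partial_\omega^{-1}$ is a two-sided inverse of $D\Xi$. The last claim then follows from Proposition~\ref{propTame} and the Nash--Moser theorem.

By continuity, it suffices to prove \eqref{eqCanonical} at $\zeta=Z(z)$ with $z\in\fs_N$, tested on vectors in $\fs_N$ and on trigonometric polynomials. Let $S=\{n\in\Lambda\mid|n|\le N\}$.

For integers $r\ge1$, choose $\omega^{(r)}\in r^{-1}\Z^\nu$ with $|\omega^{(r)}-\omega|_\infty\le1/r$. Then
\begin{equation}\label{eqRational}
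n\omega^{(r)}\ne0\quad\Longrightarrow\quad|n\omega^{(r)}|\ge\tfrac12a_0|n|^{-b}.
\end{equation}
This follows from \eqref{eqDio} if $r\ge2|n|^b/a_0$, and from $|n\omega^{(r)}|\ge1/r$ otherwise. So every finite family of distinct positive numbers $n\omega^{(r)}/2$ is admissible. For large $r$, this includes the family indexed by $S$. We mark the corresponding objects with the superscript $(r)$. The potential $\Psi^{(r)}(z)(\omega^{(r)}x)$ has period $T=2\pi r$.

For a fixed finite set of labels in $\Lambda$, the maps $F^{(r)}$ and $Z^{(r)}$ converge with all derivatives to $F$ and $Z$, by Lemma~\ref{lemAnalytic} and the proof of Proposition~\ref{propTheta}. For smooth $\phi$,
\begin{equation}\label{eqMean}
\bbE\big(\phi(\omega^{(r)}x)e^{-ijx/r}\big)=\sum_{n:\ n\omega^{(r)}=j/r}\hat\phi(n).
\end{equation}
For $j=0$, this converges to $\int\phi$, uniformly on bounded subsets of $C^\infty(\T^\nu)$. The periodic theory gives
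\[
\bbE\big(D\Psi^{(r)}v\;\partial_x^{-1}D\Psi^{(r)}v'\big)=\Omega_0(DZ^{(r)}v,DZ^{(r)}v'),\qquad v,v'\in\fs_N.
\]
No small divisors occur here, since $\partial_x^{-1}$ cancels one of the derivatives in \eqref{eqPsi}. Letting $r\to\infty$ proves the first identity.

For the second, apply \eqref{eqPeriodicComplete} to $f(\omega^{(r)}x)$ and $g(\omega^{(r)}x)$, where $f,g\in\cC$ are trigonometric polynomials. Write $t_n(f)=(D\Xi^tf)_n$. As above, the finitely many terms with $j/r=n\omega^{(r)}$, $n\in S$, converge to $2\Re(i\,\overline{t_n(g)}\,t_n(f))$.

The other terms belong to closed gaps. Let $\Lambda_r$ be the set of $n\in\Z^\nu$ such that $n\omega^{(r)}$ is positive and differs from $m\omega^{(r)}$ for all $m\in S$. For $n\in\Lambda_r$, use the admissible family on $S\cup\{n\}$, with $z_n=0$, to define
\[
t_n^{(r)}(f)=-\frac2{\varrho_n^{(r)}}\int(\partial_{\omega^{(r)}}^2f)(\theta)\,e^{-in\theta}(\partial_{\eta_n}F^{(r)})(R_\theta z)\,d\theta.
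\]
The quantities $\varrho_n^{(r)}$ and $\partial_{\eta_n}F^{(r)}$ depend on $n$ only through $n\omega^{(r)}$. By \eqref{eqMean},
\[
\bbE(f\,\partial_{\bar\zeta_j}\Xi_T)=\sum_{n:\ n\omega^{(r)}=j/r}t_n^{(r)}(f).
\]
So the remaining part of \eqref{eqPeriodicComplete} is
\begin{equation}\label{eqDouble}
2\Re\sum_{\substack{n,n'\in\Lambda_r\\ n\omega^{(r)}=n'\omega^{(r)}}}i\;\overline{t_n^{(r)}(g)}\;t_{n'}^{(r)}(f).
\end{equation}
Proposition~\ref{propActions} and the estimate of \eqref{eqTranspose} give $|t_n^{(r)}(f)|\le C_{N,f}|n|^ae^{-c|n|/N}$, uniformly in $r$. A fixed pair $(n,n')$ occurs in \eqref{eqDouble} for large $r$ exactly when $n=n'\in\Lambda\setminus S$, and then $t_n^{(r)}\to t_n$. Dominated convergence gives
\[
\int g\,\partial_\omega f=2\Re\sum_{n\in\Lambda}i\,\overline{t_n(g)}\,t_n(f)=\langle D\Xi^tg,iD\Xi^tf\rangle.
\]
This is the second identity.
\end{proof}

\section{Isospectral Tori}\label{secTori}

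It remains to identify the range of $\Xi$ and to prove that $\Xi$ is injective. We use the standard continuity of spectral data under uniform convergence of potentials \cite{JM}. The maps $k_u$ converge locally uniformly on $\C_+$, the endpoints of each $G_n$ converge, and inside an open gap $L$ converges boundedly. So the actions converge, and so do the Dirichlet data in each open gap.

\begin{lemma}\label{lemSpectrum}
Let $z\in\fs$ and $u=\Psi(z)$. Then $u\in\cO$, with heights $h_n=|z_n|$ and actions $|Z(z)_n|^2$. Its spectrum $\cS$ has finite total gap length and is homogeneous: for some $\ve>0$,
\[
|\cS\cap(E-\delta,E+\delta)|\ge\ve\delta,\qquad E\in\cS,\ \delta>0.
\]
\end{lemma}

\begin{proof}
The potentials $\Psi(\pi_Nz)$ converge to $u$, and their combs decrease to the domain $\Pi_h$. The first statement follows from Carath\'eodory's kernel theorem \cite[Theorem~1.8]{Po} and the continuity of the actions.

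Let $\gamma_n=|G_n|$. Including $m=0$, with $G_0=(-\infty,E_0]$, we claim that
\begin{equation}\label{eqGaps}
\gamma_n\le C|n|^ah_n,\qquad\dist(G_n,G_m)\ge c|n|^{-12b}\quad(m\ne n,\ |m|\le|n|).
\end{equation}
Distinct $G_n$ are disjoint, so the finitely many cases $|n|\le N_0$ of the second estimate hold after decreasing $c$. We prove the rest for finite combs, uniformly, and pass to the limit.

By the Thouless formula, $L$ is concave on $G_n$, so $\pi I_n\ge h_n\gamma_n$. By \eqref{eqJ}, $I_n$ does not decrease when the other slits are removed. Lemma~\ref{lemAnalytic} for $S=\{n\}$ then gives $I_n\le C|n|^ah_n^2$. This proves the first estimate.

For the second, take the rectangle of height $2\rho_n$ whose base runs from $k_n$ a distance $4\rho_n$ towards $k_m$. Let $k^*$ be its center. By the maximum principle, the part of $\partial\Pi_h$ with real part strictly between $k_n$ and $k_m$ has harmonic measure at $k^*$ at least that of the base in the rectangle. This is an absolute constant. By conformal invariance, the interval between $G_n$ and $G_m$ has length at least $c\Im E(k^*)$. Lemma~\ref{lemHarnack}(i) completes the proof of \eqref{eqGaps}.

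Homogeneity now follows as in \cite{DGL1}. Among the $G_n$ that meet $(E-\delta,E+\delta)$, set aside one with the least $|n|$. Since $E\in\cS$, it covers at most half of the interval. The others satisfy $c|n|^{-12b}\le2\delta$. As $\gamma_n$ decays faster than any power, their total length is at most $\delta/2$ for small $\delta$, uniformly in $E$. Larger $\delta$ are handled by monotonicity and $\sum_n\gamma_n<\infty$.
\end{proof}

\begin{prop}\label{propBijection}
The map $\Psi$ is a bijection from $\fs$ onto $\cO$, and $\Iso(\Psi(z))=\{\Psi(z')\mid|z_n'|=|z_n|\text{ for all }n\}$.
\end{prop}

\begin{proof}
Let $u\in\cO$ have heights $h$. Since $h_n\to0$, the boundary of $\Pi_h$ is locally connected, and $k_u$ extends continuously to $\R$. If $L(E)>0$, then near $E$ the continuous function $\Re k_u$ takes only finitely many values. So it is constant there, and $E$ is not in the spectrum. Thus $L=0$ on the spectrum $\cS$.

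Since $u$ has mean zero, $k_u(E)=\sqrt E+o(|E|^{-1/2})$ as $E\to-\infty$. This normalization determines the conformal map onto $\Pi_h$. Hence two elements of $\cO$ have the same Marchenko--Ostrovskii map if and only if they have the same heights. In particular, $k_u=k_{\Psi(h)}$, and Lemma~\ref{lemSpectrum} applies to $\cS$.

By Sodin--Yuditskii \cite{SY}, for a homogeneous set with finite total gap length, the set $\cR(\cS)$ of reflectionless potentials with spectrum $\cS$ is compact under locally uniform convergence, and its elements are determined by their Dirichlet data. By Kotani's theorem \cite{Ko}, the vanishing of $L$ on $\cS$ implies that $u(\theta+\omega\,\cdot)\in\cR(\cS)$ for almost every $\theta$. By compactness, this holds for every $\theta$. The same applies to every element of $\Iso(u)$.

Choose $z^N$ with moduli $\pi_Nh$ such that, in each open gap, the Dirichlet data of $\Psi(z^N)$ have the same relative position and sign as those of $u$. A subsequence of $z^N$ converges in $\fs$ to some $z$ with moduli $h$. The potentials $\Psi(z)(\omega\,\cdot)$ and $u(\omega\,\cdot)$ lie in $\cR(\cS)$ and have the same Dirichlet data. So $u=\Psi(z)$. This proves surjectivity and the description of $\Iso$.

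The map $\Psi$ is injective on finitely supported sequences, by the Its--Matveev theorem. Suppose that $\Psi(z)=\Psi(z')$ with $z\ne z'$. By Proposition~\ref{propCanonical}, $\Psi$ is a local homeomorphism. So a finitely supported sequence close to $z$ has the same image as some sequence close to $z'$. The two have the same moduli, so both are finitely supported. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
By Propositions~\ref{propTame}, \ref{propCanonical} and~\ref{propBijection}, the set $\cO=\Psi(\fs)=\Xi(\cU)$ is open and connected, and $\Phi=\Xi^{-1}$ is a smooth tame symplectic diffeomorphism. Its differential at $0$ is the inverse of \eqref{eqLinear}. Since $D\Phi=iD\Xi^t\partial_\omega^{-1}$, the gradient of $\zeta_n$ is the smooth function $-i\partial_\omega^{-1}\partial_{\bar\zeta_n}\Xi$. Therefore
\[
\{\zeta_n,\zeta_m\}=D\zeta_n(-i\partial_{\bar\zeta_m}\Xi)=0,\qquad\{\zeta_n,\bar\zeta_m\}=D\zeta_n(i\partial_{\zeta_m}\Xi)=i\delta_{nm}.
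\]
Part (c) follows from Lemma~\ref{lemSpectrum} and \eqref{eqPsi}. Part (d) follows from Proposition~\ref{propBijection}, because $Z$ commutes with rotations of the coordinates.
\end{proof}

\section{The KdV Flow}\label{secKdV}

\begin{proof}[Proof of Theorem~\ref{thmKdV}]
Up to constants, the Hamiltonians of the KdV hierarchy are the coefficients in the asymptotic expansion of $k_u$ at $-\infty$ \cite{JM}. So they are constant on $\Iso(u)$. By Theorem~\ref{thmMain}(d), $K=H\circ\Xi$ is invariant under rotations of the coordinates. Hence $\partial_{\bar\zeta_n}K=W_n\zeta_n$, where $W_n$ is real and depends only on the actions; its value is irrelevant if $\zeta_n=0$.

The sequence $(W_n\zeta_n)=D\Xi^t\nabla H$ lies in $\fs$. So $\zeta(t)=(e^{iW_nt}\zeta_n)$ is a $C^1$ curve in $\cU$. By \eqref{eqCanonical}, $u(t)=\Xi(\zeta(t))$ satisfies
\[
\partial_tu=D\Xi\;iD\Xi^t\nabla H=\partial_\omega\nabla H.
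\]
The curve $\zeta(t)$ is the uniform limit of the quasiperiodic curves $\pi_N\zeta(t)$, and $\Xi$ is uniformly continuous on the compact torus containing it. So $u(t)$ is almost periodic. The same argument applies to the higher Hamiltonians. For \eqref{eqKdV}, uniqueness follows from Gronwall's inequality, since two solutions satisfy
\[
\partial_t\int(u-u')^2=3\int(u-u')^2\,\partial_\omega(u+u').
\]

The $j$-th component of the right side of \eqref{eqTrace} has differential $f\mapsto\Omega(f,\partial_{\theta_j}u)$. That of the left side is $f\mapsto\Omega_0(D\Phi f,(in_j\zeta_n))$. They agree by Theorem~\ref{thmMain}(b),(c). Both sides vanish at $0$, and $\cO$ is connected.
\end{proof}

For Theorem~\ref{thmMaximal}, we need to recover the decay of the heights from the smoothness of the isospectral torus.

\begin{lemma}\label{lemProper}
Let $z$ be finitely supported, $h_n=|z_n|$ and $u=\Psi(z)$. Then
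\[
h_n\le4\big(k_n+2\|u\|_\infty^{1/2}\big)\max_{u'\in\Iso(u)}\left|\int e^{-in\theta}\exp\big(-\tfrac12\partial_\omega^{-2}u'\big)\,d\theta\right|.
\]
\end{lemma}

\begin{proof}
Let $S$ be the support of $z$, and assume $n\in S$. Put $f(\varphi)=\Theta(e^{i\varphi}h,e^{-i\varphi}h)$ and $u_\varphi=\Psi(e^{i\varphi}h)$. By \eqref{eqPsi},
\[
f\big((\varphi_m+m\theta)_m\big)=f_0(\varphi)\exp\big(-\tfrac12\partial_\omega^{-2}u_\varphi(\theta)\big)
\]
for some $f_0>0$. The exponent has mean zero in $\theta$, and $\int f\,d\varphi=1$. So Jensen's inequality gives $\int f_0\,d\varphi\le1$. Multiply the displayed identity by $e^{-i\varphi_n-in\theta}$ and integrate in $\varphi$ and $\theta$. The left side gives $e^{-B_{nn}/2}$, which is therefore at most the maximum in the statement. On the other hand, using the arcsine measure on $\Sigma_n$ in \eqref{eqB} gives
\[
e^{-B_{nn}/2}\ge\frac{h_n}{4\sqrt{k_n^2+h_n^2}}.
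\]
It remains to see that $h_n\le2M^{1/2}$, where $M=\|u\|_\infty$. For $E\ge-M$, let $\lambda^2=\max(E,M)$. Differentiating $\lambda^2\psi^2+\psi'^2$ for an eigensolution $\psi$ gives $L(E)\le\|\lambda^2+u-E\|_\infty/(2\lambda)\le\frac32M^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMaximal}]
Bounded subsets of $\fs$ are relatively compact, and $\Psi$ is continuous on all of $\fs$. The flow preserves the moduli of $z=\Psi^{-1}(u)$. Hence every point of $\cO$ is stable. Since $\cO$ is open and connected, it remains to show that a stable point $u$ of its closure lies in $\cO$.

First, points whose KdV orbit is dense in their isospectral torus are dense in each $\fs_N$. Indeed, on $Z(\fs_N)$,
\[
K=\sum_n(n\omega)^3I_n-3\sum_nI_n^2+O(|I|^3).
\]
This is the periodic normal form \cite[Section~14]{KP}, and it passes from $\omega^{(r)}$ to $\omega$ as in Section~\ref{secCanonical}. The frequencies $W_n=\partial K/\partial I_n$, $|n|\le N$, are real analytic in $p$ by Sections~\ref{secCombs} and~\ref{secTheta}. By the expansion, no nontrivial integer combination of them vanishes identically. So they are rationally independent for almost every $p$, and Kronecker's theorem applies.

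Choose such points $z^j$ with $u_j=\Psi(z^j)\to u$. Since $u$ is stable, the union of the tori $\Iso(u_j)$, $j\ge j_0$, is bounded in $\cC$. The functions $\exp(-\frac12\partial_\omega^{-2}u')$, with $u'$ in this union, are then bounded in $C^\infty(\T^\nu)$. By Lemma~\ref{lemProper}, the sequence $z^j$ is bounded in $\fs$. A subsequence converges to some $z$, and $u=\Psi(z)\in\cO$.
\end{proof}

\section{Failure of Analyticity and Surjectivity}\label{secSharp}

Both parts of Theorem~\ref{thmSharp} come from the accumulation of gap labels. For (a), we perturb a cnoidal wave with label $n$ in the direction of a closed gap $m$ with $k_m$ close to $k_n$. At a small imaginary amplitude, this mode collides with the mode $m-2n$. Analytic continuation exchanges the two, but the flow of $I_n$ rotates them at different speeds.

\begin{proof}[Proof of Theorem~\ref{thmSharp}(a)]
Suppose that $I_n$ extends holomorphically to a ball around $0$ in the complexification of $\cB_\kappa$. Since $\nu\ge2$, we can choose $m\in\Lambda$ such that $\delta=(k_m-k_n)/(2k_n)$ is positive and as small as we wish. For small $\delta$, we have $m-2n\notin\{0,\pm n\}$.

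By \eqref{eqCanonical}, $D\Phi\,\partial_\omega f=iD\Xi^tf$. With $z_n=h_ne^{i\varphi_n}$, this gives
\[
DI_n(\Psi(z))[\partial_\omega f]=-\int f\,\partial_{\varphi_n}\Psi(z).
\]
Extend this complex linearly, and take $f=e^{-i(m-2n)\theta}$. Apply $\partial_{z_m}$ at a point where only $z_n$ is nonzero. There, $\phi=\partial_{z_m}\Psi$ is $e^{im\theta}$ times a function of $n\theta+\varphi_n$. So $\partial_{\varphi_n}$ multiplies $\hat\phi(m-2n)$ by $-2i$, and with $u=\Psi(z)$ we obtain
\begin{equation}\label{eqHessian}
D^2I_n(u)[\phi,\partial_\omega f]=2i\,\hat\phi(m-2n).
\end{equation}
Take $\varphi_n=0$, and put $q=e^{-B_{nn}/2}$ and $Y=e^{-\tilde B_{nm}/2}$. By \eqref{eqTheta}, after multiplying $\phi$ by a nonzero constant,
\begin{equation}\label{eqCnoidal}
u=-2\partial_\omega^2\log\vartheta,\qquad\phi=\partial_\omega^2\Big(\frac{e^{im\theta}}{\vartheta}\sum_{l\in\Z}q^{l^2}Y^{2l+2}e^{iln\theta}\Big),\qquad\vartheta=\sum_{l\in\Z}q^{l^2}e^{iln\theta}.
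\end{equation}

We next find the relation between $q$ and $Y$. Let
\[
\Delta(X,X')=\sum_{j\ge0}\left(\frac{(XX')^jX}{1-(XX')^jX}-\frac{(XX')^jX'}{1-(XX')^jX'}\right).
\]
For $0<q<1$, consider $k(X)=k_n(1+2\Delta(X,q^2/X))$ on the annulus $q\le|X|\le1$. Its only singularity is a simple pole at $X=1$. Its real part is $0$ on the outer circle and $k_n$ on the inner circle. By the argument principle, it maps the open annulus conformally onto the right half-plane minus a slit $\Sigma_n$. The potential of the unit minimizer on this slit is $-\log|X|$. So $B_{nn}=-2\log q$. Since $h_m=0$, the entry $\tilde B_{nm}$ is twice the value of this potential at $k_m$. Thus \eqref{eqHessian} holds for the functions \eqref{eqCnoidal} whenever $0<q<Y<1$, $q$ is small, and
\[
\Delta(Y,q^2/Y)=\delta.
\]

Near the origin, $\Delta(X,X')=X-X'+O(|X|^2+|X'|^2)$. For small $\delta$, the equation $\Delta=\delta$ has a holomorphic solution $X=g(X')$ on a fixed disc, which is real and increasing on the real axis. We have $g(0)=\delta_1$ and $g(-\delta_1)=0$, where $\delta_1=\delta/(1+\delta)$. Set
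\[
Y=g(s^2),\qquad q=s\sqrt{g(s^2)}.
\]
These functions are holomorphic in a neighborhood of the segment $s\in i[0,\sqrt{\delta_1})$, on which $|q|\le\delta_1$. If $\delta$ is small, then $\vartheta$ is close to $1$ for $|\Im\theta|_\infty\le\kappa$. So $u$ and $\phi$ are holomorphic functions of $s$ with values in the complexification of $\cB_\kappa$, and $u$ stays in the given ball. The identity \eqref{eqHessian} holds for small $s>0$. By analytic continuation, it holds on the segment.

Let $s\to i\sqrt{\delta_1}$ along the segment. Then $Y\to0$ and $q\to0$, so $u\to0$. Since $q^{l^2}Y^{2l+2}=s^{l^2}Y^{(l+2)^2/2}$,
\[
\phi\to\delta_1^2\,\partial_\omega^2e^{i(m-2n)\theta}.
\]
The right side of \eqref{eqHessian} has a nonzero limit. The left side tends to zero, because the quadratic part of $I_n$ at $0$ is $\hat u(n)\hat u(-n)/(n\omega)$. This is a contradiction.
\end{proof}

For (b), we hide each slit deep in the channel between the imaginary axis and the previous slit.

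\begin{proof}[Proof of Theorem~\ref{thmSharp}(b)]
Let $j\ge1$. By Dirichlet's theorem, there is $n\in\Lambda$ with $|n|\le C4^j$ and $k_n\le4^{-j}$. By \eqref{eqDio}, $k_n\ge C^{-j}$. Taking a multiple of $n$, we find $n_j\in\Lambda$ such that
\[
x_j:=k_{n_j}\in[4^{-j},2\cdot4^{-j}],\qquad c\,4^{j/b_0}\le|n_j|\le C^j.
\]
Let $h^M$ be the finite comb with heights $2^{-j}$ at the labels $n_j$, $j\le M$. The sequence $(h^M)$ is unbounded in $\fs$. We show that $(Z(h^M))$ is bounded. All constants below are independent of $M$.

For $2\le j\le M$, consider the rectangle $0<x<x_{j-1}$, $0<y<2^{-j+1}$. The function $v=\Im E$, extended by zero to the slits, is subharmonic there. It vanishes on the bottom and on the vertical sides, and $v\le2xy\le1$. Comparison with $e^{\pi y/x_{j-1}}\sin(\pi x/x_{j-1})$, or the Fourier series for the harmonic measure of the top side, gives $v\le C\exp(-c2^j)$ for $y\le\frac742^{-j}$.

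The part $y>2^{-j}$ of the rectangle contains no slits. Reflecting across the vertical sides and using the interior gradient estimate, we see that the horizontal crosscut $\Gamma$ at height $\frac322^{-j}$ satisfies
\[
\int_\Gamma|E'(k)|\,|dk|=\int_\Gamma|\nabla v|\,|dk|\le C\exp(-c2^j).
\]
The endpoints of $E(\Gamma)$ lie in $G_0$ and $G_{n_{j-1}}$, on opposite sides of $G_{n_j}$. Therefore
\[
I_{n_j}\le|G_{n_j}|\le C\exp(-c2^j).
\]
The action $I_{n_1}$ is bounded by its value for a single slit, by \eqref{eqJ}. Since $|n_j|\le C^j$, the sequence $(Z(h^M))$ is bounded in $\fs$, and hence relatively compact. If $\cU=\fs$, its image under the continuous map $Z^{-1}$ would be bounded. So $\cU\ne\fs$.
\end{proof}

\end{document}
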